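# Non-liftable projective Calabi–Yau threefolds with $b_3\neq0$, and in characteristics up to 61

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $k=\overline{\mathbb F}_p$. A *Calabi–Yau threefold* is a smooth connected **projective** threefold $X$ with $\omega_X\cong\mathcal O_X$ and $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$. We say that $X$ *lifts* if, after a possible extension of $k$, it has a flat formal deformation over a complete noetherian local domain of characteristic zero. Arbitrary ramification is allowed.

### Previous results

Joshi [Jo, Conjecture 7.7.1] conjectured that $X$ lifts if and only if $H^0(X,\Omega^1)=0$ and $b_3(X)\ne0$. Lam [La, Theorem 1.2] disproved the "only if" direction for $p=5$, and Addington–Bragg [AB] did so for $p=3$. Lam left the "if" direction open. He also asked whether every non-liftable Calabi–Yau threefold has $b_3=0$ [La, Question 1.3].

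Non-liftable Calabi–Yau threefolds with $b_3=0$ were found in characteristics 2 and 3 by Hirokado [Hi], Schröer [Sr] and others. The first projective example with $p>3$ was recently found by Burek, Chmiel, Cynk and Oczko [BCCO]. It has $p=5$ and $b_3=0$. For larger primes, Cynk–van Straten [CvS] constructed non-liftable examples that are algebraic spaces. To my knowledge, no projective example was known with $b_3\neq0$, and none was known with $p\ge7$.

### New results

**Theorem A.** *For each $p\in\{2,3,5,7\}$ there is a Calabi–Yau threefold $X/k$ that does not lift and satisfies*
$$H^0(X,\Omega^1)=H^0(X,\Omega^2)=0,\qquad b_3(X)=2.$$
*All but finitely many members of the one-parameter families in §3 have these properties.*

So the remaining direction of Joshi's conjecture is false, and Lam's question has a negative answer.

**Theorem B.** *For each*
$$p\in\{7,\,11,\,13,\,17,\,19,\,23,\,29,\,37,\,41,\,53,\,61\}$$
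*there is a Calabi–Yau threefold $X/k$ with $b_3(X)=0$. In particular, $X$ does not lift.*

Van der Geer and Katsura [GK, §7] asked whether Calabi–Yau varieties of a given dimension always lift once $p$ exceeds some bound. For projective threefolds, Theorem B raises the lower limit for such a bound from 5 to 61. We do not decide whether a bound exists.

Theorem A uses Schoen's fibre products of elliptic surfaces [Sc] and their Kummer quotients, as in [KK, BCCO]. The new point is to construct a threefold that moves in characteristic $p$, although any lift would be rigid.

Theorem B starts from pencils of supersingular K3 surfaces, as in Schröer [Sr] and Ekedahl [Ek]. Our pencil has Hodge bundle of degree $p-1$, whereas the Calabi–Yau condition requires degree 2. The new point is to divide by a Coxeter element of order $(p-1)/2$, and to show that the quotient is smooth.

## 2. Two obstructions to lifting

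Suppose a Calabi–Yau threefold $X$ lifts. Since $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$, every line bundle lifts uniquely. Hence the lift is projective, and its generic fibre $X_\eta$ is Calabi–Yau. Smooth proper base change and Hodge theory give
$$b_3(X)=2+2h^1(X_\eta,T).\tag{1}$$
In particular, $b_3(X)=0$ prevents lifting.

**Lemma 2.1.** *Consider pairs $(X,L)$ over $k$ with a fixed Hilbert polynomial. Assume that $X$ is Calabi–Yau with $b_3=2$ and $H^0(T_X)=0$, and that $L$ is very ample with no higher cohomology. Then $X$ lifts for only finitely many isomorphism classes of such pairs.*

*Proof.* Put $n=h^0(L)-1$ and $d=\dim\mathrm{PGL}_{n+1}$. Consider the corresponding Hilbert scheme of $\mathbb P^n$ over $W(k)$. In its generic fibre, let $U$ be the open set of smooth connected threefolds with $H^1(\mathcal O)=H^1(T)=H^{>0}(\mathcal O(1))=0$ that are embedded by a complete linear system.

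The Euler sequence and the normal bundle sequence show that the tangent spaces of $U$ have dimension at most $d$. So the special fibre $Z$ of the closure of $U$ has dimension at most $d$.

If $X$ lifts, then so does every embedding given by $|L|$. By (1), the whole $\mathrm{PGL}_{n+1}$-orbit of $(X,L)$ lies in $Z$. This orbit has dimension $d$, because $H^0(T_X)=0$. There are only finitely many such orbits in $Z$. ∎

## 3. Proof of Theorem A

### 3.1. The elliptic surfaces

Let $c\in k\setminus\mathbb F_p$. We define two relatively minimal rational elliptic surfaces $\pi:S\to\mathbb P^1_t$ and $\pi':S'\to\mathbb P^1_t$, and a quadratic polynomial $q_c(t)$.

For **$p=2$**, take
$$S:\ y^2+xy+t^2y=x^3,\qquad S':\ y^2+xy+c^{-1}(t^2+t)y=x^3,\qquad q_c=t^2+t+c.$$
The curve $y^2+xy+ay=x^3$ has discriminant $a^3(1+a)$ and $c_4=1$. So all finite singular fibres are multiplicative.

For odd $p$, take $S:y^2=f_0(x,t)$ and $S':y^2=f_c(x,t)$, with $f_c$ as follows.

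For **$p=3$**, put
$$f_c=\bigl(x-1-c(t-1)\bigr)(x^2-t^3),\qquad q_c=(t-1)^2-c^2(t-1)+c.$$
Up to a non-zero constant, the discriminant is $t^3(t-1)^2q_c^2$. There is no triple root at finite $t$.

For **$p=5,7$**, put
$$f_c=x^3-3(a^2+tab+b^2)x-\bigl(ta^3+6a^2b+3tab^2+(t^2-2)b^3\bigr),$$
with the following data.

| $p$ | $a$ | $b$ | $q_c$ |
|---|---|---|---|
| 5 | $ct-1$ | $t+c$ | $t^2-(c^3-c)t+2c^2+1$ |
| 7 | $2c(t+1)-1$ | $t+c-1$ | $(t+2)^2-(c^3-2c)(t+2)-c(c+4)^2$ |

The roots of $f_c$ are $a\theta_i+b(\theta_i^2-2)$, where the $\theta_i$ are the roots of $\theta^3-3\theta=t$. Their differences are $(\theta_i-\theta_j)(a-b\theta_l)$, with $\{i,j,l\}=\{1,2,3\}$. In both cases, expansion gives
$$\prod_i(a-b\theta_i)=a^3-3ab^2-tb^3=-(t^2-4)q_c.\tag{2}$$
So the discriminant is a non-zero constant times $(t^2-4)^3q_c^2$.

A triple root at a finite $t\neq\pm2$ would force $a=b=0$ there. Then (2) would have a triple zero, which is impossible. At $t=\pm2$ there is a triple root exactly when $a\pm b=0$. For our values of $c$, and for $c=0$, this happens only when $p=7$ and $t=2$.

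Tate's algorithm at $\infty$ now completes the list of singular fibres. Put $(t_1,t_2)=(0,1)$ for $p=2,3$, and $(t_1,t_2)=(-2,2)$ for $p=5,7$.

| $p$ | $S$ at $t_1,t_2,\infty$ | $S'$ at $t_1,t_2,\infty$ | $S'$ at each root of $q_c$ | $\operatorname{disc}q_c$ | $q_c(t_1)q_c(t_2)$ |
|---|---|---|---|---|---|
| 2 | $I_6,I_2,IV$ | $I_3,I_3,IV$ | $I_1$ | $1$ | $c^2$ |
| 3 | $I_3,I_6,III$ | $I_3,I_2,III$ | $I_2$ | $c(c-1)^3$ | $c(c-1)^2$ |
| 5 | $I_5,I_5,II$ | $I_3,I_3,II$ | $I_2$ | $(c^2+1)^3$ | $c^2(c^2+1)^2$ |
| 7 | $I_7,III,II$ | $I_3,III,II$ | $I_2$ | $c(c+1)^2(c+4)^3$ | $-2c(c+1)^3(c+4)^2$ |

The last two columns show that the roots of $q_c$ are distinct and different from $t_1,t_2$. They also show that
$$J(c)=\frac{(t_1-t_2)^2\operatorname{disc}q_c}{q_c(t_1)q_c(t_2)}\tag{3}$$
is non-constant. This quantity is a $\mathrm{PGL}_2$-invariant of the two pairs $\{t_1,t_2\}$ and $\{q_c=0\}$.

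### 3.2. A projective crepant resolution

Let $Y=S\times_{\mathbb P^1}S'$. It is normal, and its singular points are the pairs of singular points of fibres over the same $t$. For odd $p$, let $\iota=(-1,-1)$ and $\bar Y=Y/\iota$. For $p=2$, let $\bar Y=Y$.

We use a standard fact about a threefold node $xy=zw$. Every divisorial ideal is isomorphic to a power of $(x,z)$ or of $(x,w)$. Hence blowing up a Weil divisor is an isomorphism at the node if the divisor is Cartier there, and a small resolution otherwise. Consequently:

(∗) *Suppose a projective threefold has only nodes, and each node lies on a Weil divisor that is not Cartier there. Then the threefold has a projective small resolution.*

**Proposition 3.1.** *$\bar Y$ has a resolution $X_c$ which is a Calabi–Yau threefold.*

*Proof for $p=2$.* We have $\omega_S=\pi^*\mathcal O(-1)$ and $R^1\pi_*\mathcal O_S=\mathcal O(-1)$, and likewise for $S'$. Adjunction and the Künneth formula give $\omega_Y\cong\mathcal O_Y$ and $H^1(\mathcal O_Y)=H^2(\mathcal O_Y)=0$.

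The singularity on $IV\times IV$ has tangent cone $x^3+y^3=z^3+w^3$. It is therefore rational, and one blow-up resolves it crepantly. The other singularities are nodes. Each lies on a product of two smooth fibre components, which is not Cartier there. Apply (∗).

*Proof for odd $p$.* We resolve a double cover by modifying its branch locus, in the manner of [CS].

**Step 1: the double cover.** The surface $\Sigma=S/\pm1$ is obtained from the Hirzebruch surface $\mathbf F_2$ by successively blowing up the double points of the branch curve. The cover $S\to\Sigma$ has a smooth branch curve $B\in|2(-K_\Sigma-F)|$, where $F$ is a fibre.

The fibres of $\Sigma\to\mathbb P^1$ are reduced chains of rational curves. The curve $B$ avoids their nodes, except at a fibre of type $III$. That fibre of $\Sigma$ has two components. At its node there are formal coordinates with
$$t=\alpha\beta,\qquad B=\{\alpha=\beta\},$$
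where $t$ denotes a local parameter on the base. At the two other points of $B$ in that fibre, $B\to\mathbb P^1$ is étale. The same statements hold for $\Sigma'$ and $B'$.

Put $P=\Sigma\times_{\mathbb P^1}\Sigma'$, and let $D,D'$ be the inverse images of $B,B'$. Then $\bar Y\to P$ is the double cover defined by $D+D'\in|-2K_P|$. The threefold $P$ has only nodes, and $H^i(\mathcal O_P)=0$ for $i>0$.

**Step 2: the curve $\Gamma=D\cap D'=B\times_{\mathbb P^1}B'$.** This curve is flat and generically étale over $\mathbb P^1$, so it is reduced.

For $p=3$, each of $B,B'$ consists of two sections and the curve $\theta^2=t$. For $p=5,7$, each consists of a section and the curve $\theta^3-3\theta=t$. Thus every component of $\Gamma$ is isomorphic either to a component of $B$ or, for $p=5,7$, to the smooth conic $\theta^2+\theta\theta'+\theta'^2=3$. In particular, all components of $\Gamma$ are smooth rational curves.

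By Step 1, $P,D,D'$ are smooth along $\Gamma$, except at the node $\alpha\beta=\alpha'\beta'$ of a $III\times III$ fibre. If there is such a fibre, blow up the product of fibre components given locally by $\alpha=\alpha'=0$. In the chart $\alpha'=s\alpha$, $\beta=s\beta'$, the two divisors become
$$\alpha=s\beta',\qquad s\alpha=\beta'.$$
They are smooth, and their intersection $\beta'(s^2-1)=0$ is reduced. The other chart is symmetric. This blow-up adds one smooth rational component to the intersection.

**Step 3: separating $D$ and $D'$.** Blow up one component $\Gamma_1$ of their intersection. The strict transforms are isomorphic to $D$ and $D'$. They meet in the reduced union of the remaining components. Their sum is still in $|-2K|$, since $D+D'$ has multiplicity two along $\Gamma_1$.

Repeating this gives a projective threefold $\tilde P$ on which the two divisors are disjoint. Let $X'\to\tilde P$ be the double cover. It has trivial dualizing sheaf. The direct image of its structure sheaf is $\mathcal O_{\tilde P}\oplus\omega_{\tilde P}$, so $H^1(\mathcal O_{X'})=H^2(\mathcal O_{X'})=0$.

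Identify $\Gamma$ with the fixed locus of $\iota$. The map $X'\to\bar Y$ is an isomorphism away from $\Gamma$, and $X'$ is smooth over $\Gamma$.

**Step 4: the remaining nodes.** The singularities of $X'$ are the images of the nodes $y=(n,n')\in Y$ that are not fixed by $\iota$. These lie on products of multiplicative fibres.

By the table, one coordinate of $y$ is a non-fixed node of a fibre $I_m$ with $m\ge3$. (In the case $I_6\times I_2$, inversion fixes no node of $I_6$.) Two distinct nodes of such a fibre lie on at most one common component. So some product of smooth fibre components contains $y$ but not $\iota(y)$. Its image in $X'$ is not Cartier at the image of $y$. Apply (∗). ∎

### 3.3. Differential forms

**Proposition 3.2.** *$H^0(X_c,\Omega^1)=0$ and $H^0(X_c,\Omega^2)\cong H^0(X_c,T)=0$.*

*Proof.* The rational map $Y\dashrightarrow X_c$ is étale outside codimension two. It therefore suffices to prove the vanishing on the smooth locus $Y^{\rm sm}$. This locus contains the rational surfaces $S\times0$ and $0\times S'$, where $0$ is the zero section.

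A 1-form on $Y^{\rm sm}$ restricts to zero on both surfaces. On a smooth fibre $E\times E'$ it is translation invariant and vanishes on both axes, so it restricts to zero. Generically it is thus pulled back from $\mathbb P^1$. Restricting to the section $(0,0)$ shows that it is zero.

A vector field on $Y^{\rm sm}$ induces a vector field on $\mathbb P^1$, because $Y$ is normal and $\mathcal O_Y$ has direct image $\mathcal O_{\mathbb P^1}$. If $n'$ is a singular point of a fibre of $S'$, then $(0,n')\in Y^{\rm sm}$ is a critical point of the projection. So the induced field vanishes at five points, and is zero.

The original field is therefore vertical. Along $(0,0)$ it is a section of $\mathcal O(-1)^2$, so it vanishes there. By translation invariance it vanishes on all smooth fibres. ∎

### 3.4. The third Betti number

**Proposition 3.3.** *$b_3(X_c)=2$.*

*Proof.* We use weights [De]. For a variety $Z/k$, put
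$$\beta(Z)=\sum_i(-1)^{i+1}\dim\operatorname{gr}^W_3H^i_c(Z,\mathbb Q_\ell).$$
This invariant is additive over stratifications, and equals $b_3$ for smooth projective $Z$. It vanishes on curves, on smooth cubic surfaces, and on generically smooth conic bundles over $\mathbb P^1$. The modifications in §3.2 only remove and insert such varieties and points. Hence $b_3(X_c)=\beta(\bar Y)$.

Let $j:U\hookrightarrow\mathbb P^1$ be the complement of the five singular values. Let $V,V'$ be the restrictions to $U$ of $R^1\pi_*\mathbb Q_\ell$ and $R^1\pi'_*\mathbb Q_\ell$. They are semisimple of rank two and have non-trivial unipotent local monodromy, so they are irreducible. They are not isomorphic, since only $V'$ ramifies at the roots of $q_c$.

We have $R^1\pi_*\mathbb Q_\ell=j_*V$. The sheaf $R^2\pi_*\mathbb Q_\ell$ is an extension of $\mathbb Q_\ell(-1)$ by a punctual sheaf of weight two. Now apply the Leray spectral sequence and the Künneth formula to $Y$, taking $\iota$-invariants for odd $p$.

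* Products of even-degree direct images contribute only even weights.
* The product of $j_*V$ or $j_*V'$ with a constant term also contributes only even weights, since its cohomology is concentrated in degree one.
* The product of $j_*V$ or $j_*V'$ with a punctual term has weight three only at a fibre $E\times I_2$, with $E$ smooth. Such fibres occur only for odd $p$. There $\iota$ acts on $H^1(E)\otimes H^2(I_2)$ by $-1$, so the contribution is zero.
* The sheaf $j_*V\otimes j_*V'$ is fixed by $\iota$. It is a subsheaf of $\mathcal F=j_*(V\otimes V')$, with punctual quotient of weights at most two.

Since $V$ and $V'$ are irreducible, self-dual and non-isomorphic, $H^0(\mathcal F)=H^2(\mathcal F)=0$. The group $H^1(\mathcal F)$ is pure of weight three. Thus $b_3(X_c)=h^1(\mathcal F)$.

All local monodromy is tame. For the additive fibres this follows from Ogg's formula, since the discriminant has order $2,3,4$ at the fibres $II,III,IV$. At each of the five points, the two local monodromies have one of the following forms:

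* both are non-trivial and unipotent;
* one is trivial, and the other is non-trivial and unipotent;
* both have the same eigenvalues $\lambda,\lambda^{-1}$, with $\lambda^2\ne1$.

In every case the invariants in $V\otimes V'$ have dimension two. The Grothendieck–Ogg–Shafarevich formula gives $h^1(\mathcal F)=5\cdot2-2\cdot4=2$. ∎

### 3.5. Conclusion

Carry out the construction over $\overline{k(c)}$ and spread it out. For all but finitely many $c$, we obtain a choice of $X_c$ and a very ample bundle $L_c$ without higher cohomology. The Hilbert polynomial and the fibre degree $L_c^2\cdot F$ are independent of $c$.

We claim that a fixed pair $(X,L)$ is isomorphic to $(X_c,L_c)$ for only finitely many $c$. Effective divisors of a given degree on $X$ form a bounded family, and $\operatorname{Pic}X$ is discrete. So $X$ has only finitely many fibrations over $\mathbb P^1$ with this fibre degree, up to $\mathrm{PGL}_2$.

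The fibration $X_c\to\mathbb P^1$ has finitely many singular fibres. They include those over $t_1,t_2$ and the roots of $q_c$, which are reducible or of the form $E\times I_1$. Hence $(X,L)$ allows only finitely many values of $J(c)$. Since (3) is non-constant, the claim follows.

By Lemma 2.1 and Propositions 3.1–3.3, only finitely many of the $X_c$ lift. This proves Theorem A. ∎

## 4. Proof of Theorem B

Let $p$ be a prime in Theorem B, and put $h=(p-1)/2$. Root lattices are negative definite. A *root* is a vector of square $-2$.

### 4.1. Results of Ogus

A *supersingular K3 lattice* is an even lattice $N$ of signature $(1,21)$ with $A_N=N^*/N\cong\mathbb F_p^{2\sigma}$. Such lattices exist for $1\le\sigma\le10$, and the quadratic space $A_N$ is non-split. We identify $A_N$ with $pN^*/pN\subset N/pN$. Let $\varphi$ be the Frobenius of $A_N\otimes k$.

An *$N$-marking* of a K3 surface is an isometric embedding of $N$ into its Picard group. We use the following results, valid for $p>3$ ([O1]; [O2], especially Theorem III′).

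**(O1)** Families of $N$-marked K3 surfaces are represented by a smooth algebraic space $\mathcal M_N$ of dimension $\sigma-1$. In particular, marked surfaces have no non-trivial automorphisms.

**(O2)** For a marked surface $S$, the kernel of $c_1:N\otimes k\to H^2_{\rm dR}(S)$ is $\varphi(K)$. Here $K\subset A_N\otimes k$ is totally isotropic of dimension $\sigma$, with $\dim(K+\varphi K)=\sigma+1$. Moreover,
$$\operatorname{Pic}S=N(K):=\{x\in N^*: x\bmod N\in K\}.$$
The period map $S\mapsto K$, from $\mathcal M_N$ to the variety of such subspaces, is étale and $O(N)$-equivariant.

**(O3)** Taking the ample cone gives a bijection from the marked surfaces with period $K$ to the connected components of
$$\{x\in N_{\mathbb R}:x^2>0,\ x\cdot\delta\ne0\text{ for all roots }\delta\in N(K)\}.$$

For $\sigma=2$, the period variety is the variety of all isotropic planes in $A_N\otimes k$. It is a disjoint union of two projective lines.

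### 4.2. The lattices

In the following table, $R$ is a root lattice with Coxeter number $h$, and $\chi$ is the characteristic polynomial of a Coxeter element $w$.

| $p$ | $R$ | $\chi(x)$ | $\alpha(x)$ | $\zeta$ |
|---|---|---|---|---|
| 7 | $A_2$ | $\Phi_3$ | $x-2$ | $2$ |
| 11 | $A_4$ | $\Phi_5$ | $x+2$ | $-2$ |
| 13 | $D_4$ | $(x^3+1)(x+1)$ | $x^2+2x+2$ | $4$ |
| 17 | $D_5$ | $(x^4+1)(x+1)$ | $x+2$ | $-2$ |
| 19 | $A_8$ | $\Phi_3\Phi_9$ | $x^3-x-1$ | $6$ |
| 23 | $A_{10}$ | $\Phi_{11}$ | $x^3-x-1$ | $3$ |
| 29 | $D_8$ | $(x^7+1)(x+1)$ | $x^2+x-1$ | $5$ |
| 37 | $E_7$ | $\Phi_{18}\cdot(x+1)$ | $x^3+x^2+1$ | $3$ |
| 41 | $D_{11}$ | $(x^{10}+1)(x+1)$ | $x^7+x^2+1$ | $-2$ |
| 53 | $D_{14}$ | $(x^{13}+1)(x+1)$ | $x^5-x+1$ | $7$ |
| 61 | $E_8$ | $\Phi_{30}$ | $x^3-x+1$ | $4$ |

In each row, direct calculation gives
$$\det\bigl(\alpha(w)|R\bigr)=\operatorname{Res}(\chi,\alpha)=\pm p,\tag{4}$$
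and $\zeta$ is a root of $\alpha$ of order exactly $h$ in $\mathbb F_p^\times$. For example, $|\operatorname{Res}(x^n-1,x^3-x-1)|$ equals $1,1,1,19,23,61$ for $n=1,3,5,9,11,15$. This gives the rows for $19$ and $23$, and, after $x\mapsto-x$, the row for $61$. We also write $\zeta$ for its Teichmüller lift.

Let $r=\operatorname{rk}R$, and let $q_1$ be the discriminant form of the supersingular K3 lattice with $\sigma=1$. By [Ni, Corollary 1.10.2], an even lattice with given signature and discriminant form exists if the signatures agree modulo 8 and the rank exceeds the minimal number of generators of the discriminant group.

The form $q_1\oplus(-q_R)$ needs only two generators, and $22-r\geq8$. So it is the discriminant form of an even lattice $M$ of signature $(1,21-r)$. Gluing $R$ to $M$ gives a supersingular K3 lattice $\Lambda$ with $\sigma=1$, in which $R$ is primitive and $R^\perp=M$. The element $w$ acts on $\Lambda$, and acts trivially on $M$ and on $R^*/R$.

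Define an operator $u$ on $\Lambda_{\mathbb Q}$ by
$$u=\alpha(w)\,\alpha(w^{-1})^{-1}\ \text{ on }R_{\mathbb Q},\qquad u=1\ \text{ on }M_{\mathbb Q}.$$
It commutes with $w$. It is an isometry, since $\alpha(w^{-1})$ is the adjoint of $\alpha(w)$. Put
$$N=\Lambda\cap u\Lambda.$$

For $\ell\ne p$, equation (4) shows that $u$ preserves $R\otimes\mathbb Z_\ell$. It acts trivially on the discriminant group of this lattice, because $w$ does. Hence $u$ preserves $\Lambda\otimes\mathbb Z_\ell$.

At $p$, the lattice $R\otimes\mathbb Z_p$ is unimodular. It is a sum of eigenlattices for $w$, since $h\mid p-1$. By (4), the eigenvalue $\zeta$ is simple, $\alpha(\zeta)$ has valuation one, and $\alpha$ is a unit at every other eigenvalue.

Let $e,e'$ generate the eigenlattices for $\zeta,\zeta^{-1}$. They are isotropic, and we normalize so that $e\cdot e'=1$. Over $\mathbb Z_p$, the lattices $\Lambda$, $u\Lambda$ and $N$ are the orthogonal sums of one common lattice with, respectively,
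$$\langle e,e'\rangle,\qquad\langle pe,e'/p\rangle,\qquad\langle pe,e'\rangle.$$
So $N$ is a $w$-stable supersingular K3 lattice with $\sigma=2$. It contains $M$, and $\Lambda=N+R$. Writing $\epsilon=[e]$ and $\epsilon'=[e'/p]$, we have
$$A_N=\langle\epsilon,\epsilon'\rangle\perp A_\Lambda.$$

**Lemma 4.1.** *$N\cap R$ contains no roots.*

*Proof.* Suppose it contains a root. Let $R'\subset N\cap R$ be the lattice generated by the $w$-orbit of that root. This is a root lattice of rank at most $r$, so the prime factors of its determinant are at most $r+1<p$. Hence $R'\otimes\mathbb Z_p$ is a direct summand of $R\otimes\mathbb Z_p$.

No root is orthogonal to the Coxeter plane, on which $w$ rotates through $2\pi/h$ [Bo, Ch. V, §6.2]. Therefore $\Phi_h$ divides the characteristic polynomial of $w$ on $R'$. It follows that $e\in R'\otimes\mathbb Z_p$. This contradicts $e\notin N\otimes\mathbb Z_p$. ∎

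### 4.3. A pencil of K3 surfaces

Choose a hyperbolic basis $v,v'$ of $A_\Lambda\otimes k$. One component $C\cong\mathbb P^1$ of the period variety of $N$ consists of the planes
$$K_t=\langle\epsilon+tv,\ t\epsilon'-v'\rangle,\qquad K_\infty=\langle v,\epsilon'\rangle.$$
We have $wK_t=K_{t/\zeta}$. Put $N_t=N(K_t)$. Then $N_0=\Lambda$ and $N_\infty=u\Lambda$. For $t\neq0,\infty$, the plane $K_t$ meets $\langle\epsilon,\epsilon'\rangle$ trivially. Thus
$$N_t\cap R_{\mathbb Q}=\begin{cases}R&t=0,\\ uR&t=\infty,\\ N\cap R&\text{otherwise.}\end{cases}\tag{5}$$

The hyperplanes $\delta^\perp$, for $\delta\in N^*$ with $\delta^2=-2$, are locally finite in the positive cone. So we can choose $H\in M$ with $H^2>0$ that is orthogonal only to those $\delta$ lying in $R_{\mathbb Q}$. Choose $H'\in N$ in a chamber of this hyperplane arrangement whose closure contains $H$.

Consider the open subspace of $\mathcal M_N$ over $C$ on which $H'$ is ample. By (O2) and (O3), its map to $C$ is étale and bijective on $k$-points, hence an isomorphism. We obtain a smooth projective family of marked K3 surfaces
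$$f:\mathcal S\to C$$
for which $C\to\mathcal M_N$ is an open immersion. The marking classes come from line bundles on $\mathcal S$, since $\operatorname{Br}(C)=0$.

**Lemma 4.2.** *The bundle $\lambda=f_*\omega_{\mathcal S/C}$ has degree $p-1$.*

*Proof.* Let $\mathcal H$ be the relative $H^2_{\rm dR}$, with Hodge filtration $F^1\supset F^2=\lambda$. It is self-dual, so it has degree zero.

By (O2), the kernel of $N\otimes\mathcal O_C\to\mathcal H$ has fibres
$$\langle\epsilon+t^p\varphi(v),\ t^p\epsilon'-\varphi(v')\rangle.$$
So the kernel is $\mathcal O(-p)^2$. The image $I\subset F^1$ is a subbundle of rank 20 and degree $2p$. Hence $I^\perp\cong(\mathcal H/I)^\vee$ has rank 2 and degree $2p$, and it contains $F^2$.

First-order deformations of a K3 surface are parametrized by $\operatorname{Hom}(F^2,F^1/F^2)$. A line bundle extends exactly when the image of this homomorphism is orthogonal to its Chern class. The tangent space to $C\subset\mathcal M_N$ at each point is therefore
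$$\operatorname{Hom}\bigl(F^2,(I^\perp\cap F^1)/F^2\bigr).$$
It is one-dimensional, so $I^\perp\subset F^1$. The Kodaira–Spencer map gives $T_C\cong\lambda^{-1}\otimes(I^\perp/\lambda)$. Taking degrees, $2=2p-2\deg\lambda$. ∎

The class $H$ is nef and big on every fibre. Its positive multiples have no higher cohomology, and its large multiples contract exactly the $(-2)$-curves orthogonal to $H$ [SD]. So
$$\mathcal Y=\operatorname{Proj}_C\bigoplus_{n\ge0}f_*\mathcal O(nH)$$
is flat and projective over $C$, and its formation commutes with base change.

By (5) and Lemma 4.1, the map $\mathcal S\to\mathcal Y$ is an isomorphism over $C^\circ=C\setminus\{0,\infty\}$. Each of $\mathcal Y_0$ and $\mathcal Y_\infty$ has exactly one singularity, a rational double point of type $R$.

### 4.4. The quotient

**Lemma 4.3.** *The action of $G=\langle w\rangle$ on $C$ lifts to $\mathcal Y$, and $G$ acts trivially on $\mathcal Y_0$ and $\mathcal Y_\infty$.*

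*Proof.* By (O3), $C^\circ\subset\mathcal M_N$ is exactly the locus over $C$ where $H$ is ample. This locus is $G$-stable, since $wH=H$. By (O1), $G$ acts on $\mathcal S|_{C^\circ}$, fixing the relative divisor classes in $M$.

The fibres of $f$ are smooth and not ruled. By the Matsusaka–Mumford theorem [MM], an isomorphism between the generic fibres of two such families induces a birational map between their special fibres. So $G$ acts on $\mathcal S$ by isomorphisms in codimension one. These preserve each class in $M$, up to a pull-back from $C$. In particular, they induce an action on $\mathcal Y$.

Let $\gamma$ be the automorphism of $\mathcal Y_0$ induced by $w$. It lifts to the minimal resolution $\mathcal S_0$, where it permutes the exceptional curves. Hence it preserves $R$ and $M$.

For $m\in M$, the classes $\gamma^*m$ and $m$ agree away from the exceptional curves. So $\gamma^*m-m\in R\cap M=0$. By the gluing between $R$ and $M$, it follows that $\gamma$ acts trivially on $R^*/R$.

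A non-trivial symmetry of a connected ADE diagram acts non-trivially on $R^*/R$. Thus $\gamma$ acts trivially on $R$, and hence on $\operatorname{Pic}\mathcal S_0$. By (O1), $\gamma=1$. At $\infty$, use the same argument with $uR\subset u\Lambda$. ∎

Define the projective threefold
$$X=\mathcal Y/G\longrightarrow C/G=\mathbb P^1_s,\qquad s=t^h.$$
We claim that
$$\mathcal Y=X\times_{\mathbb P^1}C.\tag{6}$$
This is clear over $C^\circ$, where $G$ acts freely. Near $t=0$, let $A=\bigoplus_{i=0}^{h-1}A_i$ be the eigenspace decomposition of a $G$-stable affine chart, with $t\in A_1$. Since $G$ acts trivially on $A/tA$, we have $A_i=tA_{i-1}$ for $0<i<h$. Hence $A=A_0[t]/(t^h-s)$. The same holds at $\infty$.

So $X\to\mathbb P^1$ is flat, with the same fibres as $\mathcal Y\to C$. In particular, $X$ is smooth except possibly at the two rational double points of the fibres.

### 4.5. Smoothness

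Since $p\ge7$, the rational double point has its classical equation $\phi=0$ [A2]. This equation is weighted homogeneous of degree $h$:

| type | $\phi$ | weights of $x,y,z$ |
|---|---|---|
| $A_r$ | $xy+z^{r+1}$ | $1,\ r,\ 1$ |
| $D_r$ | $x^2+y^2z+z^{r-1}$ | $r-1,\ r-2,\ 2$ |
| $E_7$ | $x^2+y^3+yz^3$ | $9,\ 6,\ 4$ |
| $E_8$ | $x^2+y^3+z^5$ | $15,\ 10,\ 6$ |

The weights sum to $h+1$, so the residue 2-form has weight one.

Let $m_1=1,m_2,\dots,m_r$ be a monomial basis of the Jacobian algebra of $\phi$. These monomials have weight at most $h-2$. The versal family
$$\mathcal V=\Bigl\{\phi+\sum a_im_i=0\Bigr\}\longrightarrow\mathbb A^r$$
is $\mathbb G_m$-equivariant when $a_i$ has weight $d_i=h-\operatorname{wt}(m_i)$. Thus $d_1=h$, and $0<d_i<h$ for $i>1$.

We use Artin's theorem on simultaneous resolution ([A1]; see also [SB, §2]). The functor of simultaneous minimal resolutions of $\mathcal V/\mathbb A^r$ is represented by an algebraic space $\mathrm{Res}$ with a unique point over $0$. Its complete local ring $\mathcal R$ at that point is finite over $k[[a_1,\dots,a_r]]$. This ring depends only on the completion of the family at the singularity.

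**Lemma 4.4.** *Let $a_i(t)\in k[[t]]$ satisfy $\operatorname{ord}a_i(t)>d_i$ for all $i$. In any simultaneous resolution of the corresponding deformation, every exceptional curve of the special fibre extends over $k[t]/(t^2)$.*

*Proof.* By functoriality, $\mathbb G_m$ acts on $\mathrm{Res}$, and hence on $\mathcal R$. Let $E$ be an exceptional curve in the minimal resolution $\tilde V$ of $\{\phi=0\}$. The obstruction to extending $E$ is an equivariant linear map from the tangent space of $\mathrm{Res}$ to
$$H^1(E,N_E)=H^1(E,\omega_E\otimes\omega_{\tilde V}^{-1}).$$
The group $\mathbb G_m$ acts trivially on $H^1(E,\omega_E)=k$, and the residue form trivializes $\omega_{\tilde V}$. So the obstruction is the differential of a homogeneous element $g$ in the maximal ideal of $\mathcal R$, of weight $\varepsilon=\pm1$. The sign will not matter.

Since $g$ is integral over $k[[a]]$, it satisfies an equation
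$$g^n+c_1(a)g^{n-1}+\dots+c_n(a)=0.$$
Taking homogeneous parts, we may assume that $c_j$ has weight $\varepsilon j$. In particular, $c_j=0$ if $\varepsilon=-1$.

The given resolution defines a homomorphism $\mathcal R\to k[[t]]$. Our hypothesis gives $\operatorname{ord}c_j(a(t))>j$ for all $j$. The equation then forces $\operatorname{ord}g(t)>1$. So the first-order obstruction vanishes. ∎

**Proposition 4.5.** *$X$ is smooth.*

*Proof.* At the singular point of the fibre $s=0$, versality gives $X$ a formal equation
$$\phi+\sum a_i(s)m_i=0,\qquad a_i(0)=0.$$
Suppose $X$ is singular there. Then $s^2$ divides $a_1(s)$. By (6), $\mathcal Y$ is given by the coefficients $a_i(t^h)$. These satisfy
$$\operatorname{ord}a_1(t^h)\ge2h>d_1,\qquad\operatorname{ord}a_i(t^h)\ge h>d_i\quad(i>1).$$

Apply Lemma 4.4 to $\mathcal S\to\mathcal Y$. It shows that all classes in $R$ extend to $\mathcal S$ modulo $t^2$. Since $\Lambda=N+R$, the whole $\Lambda$-marking extends.

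By (O1), $\mathcal M_\Lambda$ is smooth of dimension zero. So this first-order deformation is trivial. This contradicts the fact that $C\to\mathcal M_N$ is an open immersion. The argument at $\infty$ is the same, using $u\Lambda=N+uR$. ∎

### 4.6. Conclusion

The fibres of $\rho:X\to\mathbb P^1$ are K3 surfaces with at worst rational double points. Hence $\omega_{X/\mathbb P^1}=\rho^*\mathcal O(d)$ for some $d$. By (6), this bundle pulls back to $\omega_{\mathcal Y/C}$, and then to $\omega_{\mathcal S/C}$. Lemma 4.2 gives $hd=p-1$. So $d=2$, and $\omega_X\cong\mathcal O_X$.

We also have $\rho_*\mathcal O_X=\mathcal O$, $R^1\rho_*\mathcal O_X=0$ and $R^2\rho_*\mathcal O_X=\mathcal O(-2)$. Therefore $H^1(\mathcal O_X)=H^2(\mathcal O_X)=0$, and $X$ is a Calabi–Yau threefold.

Finally, $f$ is smooth and proper over the simply connected curve $C$. So the sheaves $R^if_*\mathbb Q_\ell$ are constant, and they vanish for odd $i$. Thus $H^3(\mathcal S,\mathbb Q_\ell)=0$.

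The map $\mathcal S\to X$ is a surjective morphism of smooth projective threefolds, so pull-back on $\mathbb Q_\ell$-cohomology is injective. Hence $b_3(X)=0$. By (1), $X$ does not lift. This proves Theorem B. ∎

## References

- [AB] N. Addington, D. Bragg, *Hodge numbers are not derived invariants in positive characteristic*, arXiv:2106.09949.
- [A1] M. Artin, *Algebraic construction of Brieskorn's resolutions*, J. Algebra 29 (1974).
- [A2] M. Artin, *Coverings of the rational double points in characteristic p*, in Complex Analysis and Algebraic Geometry (1977).
- [Bo] N. Bourbaki, *Groupes et algèbres de Lie*, Chapters IV–VI.
- [BCCO] D. Burek, T. Chmiel, S. Cynk, M. Oczko, *A projective Calabi–Yau threefold in characteristic 5 non-liftable to characteristic 0*, arXiv:2611.15943.
- [CS] S. Cynk, T. Szemberg, *Double covers and Calabi–Yau varieties*, Banach Center Publ. 44 (1998).
- [CvS] S. Cynk, D. van Straten, *Small resolutions and non-liftable Calabi–Yau threefolds*, arXiv:0804.0668.
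- [De] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).
- [Ek] T. Ekedahl, *On non-liftable Calabi–Yau threefolds*, arXiv:math/0306435.
- [GK] G. van der Geer, T. Katsura, *On the height of Calabi–Yau varieties in positive characteristic*, arXiv:math/0302023.
- [Hi] M. Hirokado, *A non-liftable Calabi–Yau threefold in characteristic 3*, Tohoku Math. J. 51 (1999).
- [Jo] K. Joshi, *Crystalline aspects of geography of low dimensional varieties I: Numerology*, arXiv:1403.6402.
- [KK] G. Kapustka, M. Kapustka, *Fiber products of elliptic surfaces with section and associated Kummer fibrations*, Internat. J. Math. 20 (2009).
- [La] Y. H. J. Lam, *Calabi–Yau threefolds over finite fields and torsion in cohomologies*, arXiv:2009.09951.
- [MM] T. Matsusaka, D. Mumford, *Two fundamental theorems on deformations of polarized varieties*, Amer. J. Math. 86 (1964).
- [Ni] V. Nikulin, *Integral symmetric bilinear forms and some of their applications*, Math. USSR Izv. 14 (1980).
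- [O1] A. Ogus, *Supersingular K3 crystals*, Astérisque 64 (1979).
- [O2] A. Ogus, *A crystalline Torelli theorem for supersingular K3 surfaces*, in Arithmetic and Geometry II, Progr. Math. 36 (1983).
- [SD] B. Saint-Donat, *Projective models of K3 surfaces*, Amer. J. Math. 96 (1974).
- [Sc] C. Schoen, *On fiber products of rational elliptic surfaces with section*, Math. Z. 197 (1988).
- [Sr] S. Schröer, *Some Calabi–Yau threefolds with obstructed deformations over the Witt vectors*, arXiv:math/0302064.
- [SB] N. I. Shepherd-Barron, *Weyl group covers for Brieskorn's resolutions in all characteristics and the integral cohomology of G/P*, arXiv:1711.10439.
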